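\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{paragr}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\CC}{\mathbf{C}}
\renewcommand{\AA}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Der}{\mathrm{D}}
\newcommand{\gm}{\mathit{gm}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\GH}{\Gamma_{\mathcal H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Poinc}{\mathrm{Poinc}}
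\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}

\title{Roots of exponential Gauss--Manin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study which equations can be solved within the class of connections of
exponential geometric origin. We prove that a connection on a smooth complex
variety, with arbitrary irregular singularities, belongs to this class as soon as
one of its tensor powers does. This answers the analogue, for exponential
Gauss--Manin systems, of Serre's question on lifting motives through isogenies.
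It implies that a holonomic function which is algebraic over exponential period
functions is itself an exponential period function. The proof goes through an
implicit function theorem for connections on curves. Although the connections
are wildly ramified, the only automorphic input is the unramified geometric
Langlands theorem for $\mathrm{GL}_n$.
\end{abstract}
\maketitle

\section*{Introduction}

A root of an algebraic number is algebraic. So is any solution of polynomial
equations with algebraic coefficients at which the Jacobian matrix is injective.
Among linear differential equations, those which come from geometry play the
part of the algebraic numbers, and one may ask whether they have the same two
properties. Given a morphism of complex varieties $f\colon Y\to X$ and a function
$h$ on $Y$, the integrals $\int e^h\omega$ along the fibres of $f$ are governed by
the exponential Gauss--Manin system $f_*e^h$; see \cite{FJ,Kon}. Throughout this
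article, a holonomic $\cD$-module is called \emph{geometric} if each of its simple
constituents occurs in such a system. Geometric connections are irregular in
general. The first property is the implication
\[
\text{$\cV^{\otimes m}$ is geometric for some $m\geq1$}
\quad\Longrightarrow\quad\text{$\cV$ is geometric.}
\]
It says that geometric connections remain geometric when their structure group
is lifted through an isogeny. The corresponding question for motives was raised
by Serre \cite[\S8]{Ser94} and studied by Patrikis \cite{Pat}. The basic example
is the Kuga--Satake construction, which works because the spin representation
happens to have weight one. Further examples rely on rigidity \cite{Pat2}.
We prove the implication for every connection on every smooth complex variety
(Theorem~\ref{thm:roots}). It follows that exponential period functions are
algebraically closed among holonomic functions (Corollary~\ref{cor:functions}),
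and that simple convolution roots of geometric modules on an affine space are
geometric (Corollary~\ref{cor:convolution}).

We deduce this from the second property, which we prove on curves
(Theorem~\ref{thm:implicit}). Let $\cV$ be an irreducible connection on an affine
curve, with rational exponents and geometric determinant. Let $\Phi_1,\dots,\Phi_m$
be expressions built from direct images, inverse images and tensor products.
If every $\Phi_i(\cV)$ is geometric and the derivative
\[
\Ext^1(\cV,\cV)\to\bigoplus_i\Ext^1\bigl(\Phi_i(\cV),\Phi_i(\cV)\bigr)
\]
is injective, then $\cV$ is geometric. Statements of this kind go back to
Simpson's conjecture on rigid local systems \cite{Sim} and to its extension to
jump loci by Budur and Wang \cite{BW}. Rigid connections on the line were treated
by Katz \cite{Katz96} and, with irregular singularities, by Arinkin \cite{Ari}.
The closest earlier work is that of F{\ae}rgeman \cite{Fae} on rigid $G$-local
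systems with regular singularities. The idea of deducing geometric origin from
geometric Langlands duality, through the direct summand attached to an isolated
point, is his. His argument uses a spectral decomposition and Hecke eigensheaves
with the same ramification as $\cV$.

We attach no eigensheaf to $\cV$. Instead we conjugate it by the universal
automorphism $g$ of the theory of $\cD$-modules which fixes geometric objects.
This is a categorified form of Ayoub's motivic Hopf algebra \cite{Ay}, in the
spirit of the $2$-motives of Scholze and Aoki \cite{Aoki}. Lam \cite{Lam} reports
on forthcoming work of Ayoub and Scholze in which a motivic Galois group acts on
de Rham moduli spaces. The conjugate $g\cV$ has coefficients in a large tensor
category, and the main difficulty is to show that $\Hom(\cV,g\cV)$ is finite
dimensional in the sense of Kimura \cite{Kim} (Proposition~\ref{prop:finite}).
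To do so we twist by \emph{unramified} connections of large rank $n$. The
cohomology of such a twist grows linearly in $n$, while the number of parameters
grows quadratically (Proposition~\ref{prop:nodelta}).

Two problems are left untouched. We say nothing about Serre's question for
motives over a point, which connections do not see. Nor do we prove the implicit
function theorem beyond curves, where it would include Simpson's conjecture for
cohomologically rigid local systems; see Remark~\ref{rem:surfaces}.

\section{Conjugation of $\cD$-modules}

\begin{paragr}\label{par:conventions}
Varieties are quasi-projective schemes over $\CC$. Let $\mathrm{Pr}$ be the
$\infty$-category of presentable stable $\CC$-linear $\infty$-categories and
colimit preserving functors. The derived $\infty$-categories of $\cD$-modules,
with the operations $f^!$, $f_*$ and $\boxtimes$, form a symmetric monoidal
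functor
\[
\Der\colon\mathrm{Corr}\to\mathrm{Pr}
\]
on correspondences of varieties \cite[Ch.~4]{GR}. In particular
$\Der(X)\otimes\Der(Y)\cong\Der(X\times Y)$. We put
$M\otimes N=\Delta^!(M\boxtimes N)$. For smooth $X$ we use left modules,
normalized so that $\otimes$ and $f^!$ are the derived tensor product and
pullback of $\cO$-modules. De Rham cohomology $\DR(X,-)$ is then an even shift of
the direct image by $p\colon X\to\operatorname{Spec}\CC$. A \emph{connection} is a
vector bundle with an integrable connection.

A holonomic complex $M$ is compact, and
$\Hom(M,N)\cong p_*(\mathbb DM\otimes N)$ for every $N$. By the projection
formula, $f^*M$ and $f_!M$ therefore satisfy the usual adjunctions against
arbitrary objects.

For a function $h$ on $Y$, let $e^h$ be the pullback of $(\cO_{\AA^1},d+dt)$.
We denote by $\Der_\gm(X)$ the localizing subcategory of $\Der(X)$ generated by
the objects $f_*e^h$, for all $f\colon Y\to X$ and all $h$. Its objects are called
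\emph{geometric}. By base change they are stable under $f_*$, $f^!$ and $\otimes$.
\end{paragr}

\begin{lemma}\label{lemma:simple}
The category $\Der_\gm(X)$ is generated by a set of simple holonomic modules which
is stable under duality. Every simple subquotient of a cohomology module of a
geometric object belongs to this set.
\end{lemma}
\begin{proof}
The argument is the usual one; compare \cite[\S2]{Cis} for $\ell$-adic sheaves.
By resolution of singularities and induction on $\dim Y$, we may restrict to
generators for which $Y$ is smooth, connected, and projective over $X\times\AA^1$.
Write $Y$ as the preimage of $\AA^1$ in a smooth variety $\overline Y$ projective
over $X\times\PP^1$, with a normal crossing divisor at infinity. The $!$- and
$*$-extensions of $e^h$ to $\overline Y$ agree, so they are simple. By Mochizuki's
decomposition theorem \cite{Moc}, $f_*e^h$ is a finite sum of shifts of simple
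holonomic modules. Its dual is a shift of $f_*e^{-h}$. We take the set of all
these simple summands. The modules which are unions of finite extensions of its
elements are stable under subquotients, extensions and sums, whence the last
assertion.
\end{proof}

Thus the definition agrees with that of the introduction, and geometric holonomic
complexes are also stable under $\mathbb D$, $f^*$ and $f_!$. A connection is
geometric if its pullback by a dominant morphism is geometric. Indeed one reduces,
by taking a multisection, to a dense open immersion or a finite \'etale cover
$f$, and then $\cV$ is a submodule of a cohomology module of $f_*f^!\cV$.

Since $\Der_\gm(X)$ is generated by compact objects of $\Der(X)$, the inclusion
has a colimit preserving right adjoint $\pi\colon\Der(X)\to\Der_\gm(X)$.

\begin{lemma}\label{lemma:pi}
The functor $\pi$ commutes with $f^!$, with $f_*$, and with tensor products by
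geometric objects.
\end{lemma}
\begin{proof}
These operations preserve geometric objects, so it suffices to see that they
preserve the kernel of $\pi$. By stability under duality, $\pi N=0$ if and only
if $p_*(K\otimes N)=0$ for every geometric $K$. The projection formula concludes.
\end{proof}

\begin{prop}\label{prop:group}
There are a commutative algebra $\cH$ in $\mathrm{Pr}$ and an $\cH$-linear
automorphism $g$ of the lax symmetric monoidal functor $\Der(-)\otimes\cH$ on
$\mathrm{Corr}$ with the following properties. We write $M$ for $M\otimes\one$.
\begin{itemize}
\item[(a)] The restriction of $g$ to $\Der_\gm$ is isomorphic to the inclusion,
as a morphism of lax symmetric monoidal functors.
\item[(b)] The functor $\GH=\Hom(\one,-)\colon\cH\to\Der(\CC)$ preserves colimits,
and $\GH(gM)\cong\pi M$ for $M$ in $\Der(X)$. In particular $\GH(\one)=\CC$.
\item[(c)] There is a morphism of commutative algebras
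$\varepsilon\colon\cH\to\Der(\CC)$ which takes $g$ to the identity.
\end{itemize}
\end{prop}
\begin{proof}
Lax symmetric monoidal functors $\mathrm{Corr}\to\mathrm{Pr}$ are the commutative
algebras for Day convolution \cite[\S2.2.6]{HA}. Form the pushout
\[
\mathbf H=\Der\otimes_{\Der_\gm}\Der ,
\]
with its two maps $u,v\colon\Der\to\mathbf H$, and let $\cH$ be its value at the
point. Each of $u$ and $v$ extends to a morphism of algebras
$\Der(-)\otimes\cH\to\mathbf H$. These two morphisms are equivalences. Indeed $X$
is its own dual in $\mathrm{Corr}$, and coevaluation and evaluation give a functor
\[
\mathbf H(X)\to\Der(X)\otimes\Der(X)\otimes\mathbf H(X)
\to\Der(X)\otimes\mathbf H(X\times X)\to\Der(X)\otimes\cH ,
\]
which is an inverse by the triangle identities. We set $g=u^{-1}v$. Then (a) holds
by construction, and the codiagonal $\mathbf H\to\Der$ gives (c).

The map $u$ is a base change of the inclusion $\Der_\gm\subset\Der$. Unwinding the
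bar construction and Day convolution expresses $u_X$ as a colimit of functors
\[
\cA\otimes\Der_\gm(Y)\to\cA\otimes\Der(Y),\qquad
\cA=\Der(Y_0)\otimes\Der_\gm(Y_1)\otimes\dots\otimes\Der_\gm(Y_n).
\]
Each of them has the right adjoint $\mathrm{id}\otimes\pi$ in $\mathrm{Pr}$. By
Lemma~\ref{lemma:pi}, these right adjoints commute with all transition functors.
The adjunction thus passes to the colimit, compatibly with the canonical functors
into it (apply \cite[Cor.~4.7.4.18]{HA} to the diagram of right adjoints). Hence
$u_X$ has a colimit preserving right adjoint, which must be
$\mathrm{id}\otimes\GH$. The term where $n=0$, $Y_0$ is the point and $Y=X$ shows
that its composite with $v_X$ is $\pi$. This is (b).
\end{proof}

\begin{paragr}\label{par:constructions}
The equivalence $g$ commutes with $f^!$, $f_*$ and $\otimes$, and is the identity
over the point. So, for a connection $\cV$, the object $g\cV$ is dualizable and
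its fibre at a closed point $x$ is $\cV_x\otimes\one$. For an object $R$ of $\cH$
we write $\coh^i(R)=\coh^i(\GH R)$.

A \emph{construction} on $X$ is an expression $\Phi$ formed from a variable
holonomic complex on $X$ and from fixed geometric holonomic complexes, using
finitely many operations $f^!$, $f_*$, $f^*$, $f_!$ and $\otimes$. If the variable
occurs $w$ times, then $\Phi(M)=F(M,\dots,M)$ for a functor $F$ which is exact in
each of its $w$ variables. The Leibniz rule defines a derivative
\[
d\Phi\colon\Ext^1(M,M)\to\Ext^1(\Phi M,\Phi M).
\]
Let $R$ be a commutative algebra in $\cH$. If we read $f^*$ and $f_!$ as partially
defined left adjoints, then $\Phi$ is a partially defined functor on
$\Der(X)\otimes\Mod_R(\cH)$, and it commutes with the equivalence $g$. By
\ref{par:conventions}, it is defined on $M\otimes R$ for holonomic $M$, with value
$\Phi(M)\otimes R$. Therefore
\begin{equation}\label{eq:Phi}
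\Phi(gM\otimes R)\cong g\Phi(M)\otimes R ,
\end{equation}
compatibly with change of $R$.
\end{paragr}

\section{Twists by unramified connections}

\begin{paragr}
Let $S$ be a smooth projective connected curve of genus $\gamma\geq2$. Let $\LS_n$
be the derived stack of connections of rank $n$ on $S$, with universal connection
$\cG$, and let $\Bun_n$ be the stack of vector bundles of rank $n$. The vacuum
Poincar\'e sheaf $\Poinc$ on $\Bun_n$ is the $!$-direct image of an object $e^\chi$
along a schematic morphism of finite type. Its source classifies flagged bundles
whose graded pieces are prescribed powers of a square root of $\Omega^1_S$. We use
this square root to trivialize the usual half-twist. We need the following part
of the geometric Langlands theorem.
\end{paragr}

\begin{thm}[Gaitsgory, Raskin et al.\ \cite{GLC}]\label{thm:GLC}
There is an action $\star$ of $\QCoh(\LS_n)$ on $\Der(\Bun_n)$ in which
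$\cG^{\boxtimes N}$ acts by the $N$-fold Hecke functor of the standard
representation. The functor $P\mapsto P\star\Poinc$ is fully faithful.
\end{thm}

The latter functor is the embedding of $\QCoh(\LS_n)$ in ind-coherent sheaves with
nilpotent singular support, followed by the inverse of the Langlands equivalence.

\begin{paragr}
An $\fS_N$-equivariant object $K$ of $\Der(S^N)$ is called \emph{$n$-negligible} if
\[
\DR(S^N,K\otimes\cG^{\boxtimes N})^{\fS_N}=0\quad\text{in $\QCoh(\LS_n)$.}
\]
This is the kind of vanishing considered by Frenkel, Gaitsgory and Vilonen
\cite{FGV}.
\end{paragr}

\begin{lemma}\label{lemma:negligible}
If $K$ is $n$-negligible, so is $\GH(gK\otimes c)$ for every object $c$ of $\cH$.
\end{lemma}
\begin{proof}
For a smooth map $Y\to\Bun_n$ from an affine variety, let $\cK_Y$ be the
restriction of $\cG^{\boxtimes N}\star\Poinc$ to $S^N\times Y$, with the equivariant
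structure induced from $\cG^{\boxtimes N}$. The Hecke functor is pullback and
pushforward along smooth projective morphisms, up to a shift and a twist of order
at most two. Thus $\cK_Y$ is geometric, by smooth base change. By
Theorem~\ref{thm:GLC}, $K$ is $n$-negligible if and only if
\[
\bigl(\mathrm{pr}_{Y*}(\mathrm{pr}_{S^N}^!K\otimes\cK_Y)\bigr)^{\fS_N}=0
\]
for every $Y$. This functor of $K$ commutes with $g$ by
Proposition~\ref{prop:group}(a). It also commutes with $\GH(-\otimes c)$, which
acts on the other tensor factor.
\end{proof}

\begin{prop}\label{prop:nodelta}
Let $\cV$ be a connection on a smooth connected affine curve $U$. There are an
integer $N\geq1$ and a dense open subset $U_N\subset U^N$ with the following
property. For $\underline x\in U_N(\CC)$ and $c$ in $\cH$, the delta module
$\delta_{\underline x}$ is not a subquotient of any cohomology module of
$\GH\bigl((g\cV)^{\boxtimes N}\otimes c\bigr)$.
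\end{prop}
\begin{proof}
We may shrink $U$ and pass to a finite \'etale cover. So we assume that
$\Omega^1_U$ is trivial and that the compactification $j\colon U\to S$ has genus
$\gamma\geq2$. Fix $y\in U$ and let $\cN$ be the $!$-extension to $U$ of
$\cV|_{U-y}$. For a connection $\cG'$ of rank $n$ on $S$, the complex
$\DR(U,\cN\otimes\cG')$ computes the cohomology of the pair $(U,y)$, so it is
concentrated in degree $1$. By the index formula \cite[II.6.21]{Del}, its
dimension is $en$, where $e$ depends only on $\cV$. Since $j_*\cN$ is coherent, the
complex $\DR(S,j_*\cN\otimes\cG)$ on $\LS_n$ is perfect. It is thus a vector bundle
of rank $en$ placed in degree $1$. Choose an odd $n$ such that
\[
N:=en+1\leq n^2(\gamma-1).
\]
The $N$-th exterior power of this bundle vanishes, which means that
$(j_*\cN)^{\boxtimes N}$ is $n$-negligible. By Lemma~\ref{lemma:negligible}, so is
the direct image to $S^N$ of
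\[
K=\GH\bigl((g\cN)^{\boxtimes N}\otimes c\bigr).
\]
We view $K$ as a complex of modules over $A=\cD(U^N)$.

We test this vanishing on opers. Put $L=(\Omega_S^1)^{(1-n)/2}$ and
$L'=(\Omega_S^1)^{(1+n)/2}$. There is a differential operator $P_0\colon L\to L'$
of order $n$ with symbol $1$; see \cite{BD}. The sheaf of operators of order less
than $n$ has graded pieces $(\Omega^1_S)^i$ for $1\leq i\leq n$, and these have no
$\coh^1$ for $i\geq2$. So the symbols of global operators of order less than $n$
span a space of dimension $1+n^2(\gamma-1)$. Choose such operators
$Q_1,\dots,Q_N$ with linearly independent symbols $\sigma_1,\dots,\sigma_N$. We
regard the symbols as functions on $T^*U$. The function
\[
\Delta(z_1,\dots,z_N)=\det\bigl(\sigma_a(z_i)\bigr)
\]
on $T^*U^N$ is then nonzero.

The operator $P=P_0+\sum_at_aQ_a$ defines a family of connections of rank $n$ on
$S$, parametrized by $\CC[t]=\CC[t_1,\dots,t_N]$. The de Rham cohomology of a
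$\cD(U)$-module $M$ twisted by this family is the complex $P\colon M[t]\to M[t]$
in degrees $0$ and $1$. Let $\cB$ be the Koszul complex, in degrees $-N,\dots,0$,
of the commuting operators $P^{(1)},\dots,P^{(N)}$ acting on $A[t]$ by left
multiplication. Negligibility implies that the sign-isotypic part of
$\cB\otimes_AK$ is zero.

We now eliminate the variables $t$, as in Sklyanin's separation of variables
\cite{Skl}. Let $\cB_m\subset\cB$ consist, in degree $-i$, of the polynomials of
degree at most $m-i$. Then $\cB_0=A$, and $\cB_m/\cB_{m-1}$ is the part of degree
$m$ of the Koszul complex of the $N$ linear forms $\sum_at_aQ_a^{(i)}$. It is a
bounded complex of finite free $A$-modules. Filter it by the order of operators,
giving $t_a$ the weight $n-\operatorname{ord}Q_a$ and each Koszul generator the
weight $n$. The graded complex is the part of degree $m$ of the Koszul complex of
the forms $\sum_at_a\sigma_a(z_i)$. For $m\geq1$ it is exact where $\Delta\neq0$,
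and so is its dual. Hence the cohomology modules of
$(\cB_m/\cB_0)^\vee=\Hom_A(\cB_m/\cB_0,A)$ have characteristic variety in
$\{\Delta=0\}$.

Let $s\in\coh^i(K)$ be sign-isotypic. It vanishes in $\cB\otimes_AK$, hence in some
$\cB_m\otimes_AK$. The map $s\colon A\to K[i]$ therefore factors through
$(\cB_m/\cB_0)^\vee[1]$. So $As$ has characteristic variety in $\{\Delta=0\}$.
Where $\fS_N$ acts freely, $\coh^i(K)$ is generated by its sign-isotypic sections,
by Galois descent. We may thus take for $U_N$ the set of tuples of distinct points
of $U-y$ such that $\Delta$ does not vanish identically on the cotangent fibre.
\end{proof}

\begin{paragr}\label{par:defect}
A complex of $\cD$-modules on a smooth variety $X$ has \emph{defect at most $e$}
if every coherent submodule of its cohomology has characteristic variety of
dimension at most $\dim X+e$. This property is preserved by restriction to open
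subsets and by tensor product with a connection. It is also preserved by
arbitrary direct images $f_*$; see \cite[\S2]{Ras}.
\end{paragr}

\begin{cor}\label{cor:defect}
For every $m$ and every $c$, the complex
$\GH\bigl((g\cV)^{\boxtimes m}\otimes c\bigr)$ has defect at most $N-1$.
\end{cor}
\begin{proof}
Let $I\subset\{1,\dots,m\}$ have $N$ elements. As a complex of $\cD(U^I)$-modules,
our complex is the one in Proposition~\ref{prop:nodelta}, with the other factors
absorbed in $c$. A free module has every delta module as a quotient. So each
cohomology class $s$ is killed by a nonzero element of $\cD(U^I)$.

Let $\Lambda$ be a component of the characteristic variety of $\cD(U^m)s$, and let
$J$ be maximal such that $\Lambda\to(T^*U)^J$ is dominant. We have just seen that
$|J|<N$. By maximality, each of the other factors adds at most $1$ to the
transcendence degree. Hence $\dim\Lambda\leq2|J|+(m-|J|)\leq m+N-1$.
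\end{proof}

\section{Finite dimensionality}

\begin{paragr}\label{par:exponents}
Let $U$ be a smooth connected affine curve, $j\colon U\to S$ its compactification
and $D=S-U$. A connection $\cV$ on $U$ has \emph{rational exponents} if its formal
completion at each $x\in D$ becomes, after a ramified covering, an iterated
extension of connections $e^p$. This completion then extends to a connection on
$\Gm$ which has the same property globally after a Kummer covering
\cite[\S2.4]{Katz87}. Pulling back by a local parameter, we get a geometric
connection $\cV^{(x)}$ on a punctured Zariski neighbourhood of $x$ which is
formally isomorphic to $\cV$ at $x$.

In this section $\cV$ has rational exponents. We put
\[
\cE_0=\cV^\vee\otimes\cV,\qquad\cE=\cV^\vee\otimes g\cV,\qquad
C=\DR(U,\cE)\in\cH .
\]
\end{paragr}

\begin{lemma}\label{lemma:R}
There is a commutative algebra $\cR$ in $\Der(S)\otimes\cH$ whose unit
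$\cO\to\cR$ is invertible on the fibre at each point of $D$, and such that
$\cE\otimes\cR|_U\cong\cE_0\otimes\cR|_U$ as $\cR|_U$-modules.
\end{lemma}
\begin{proof}
Let $S_x$ be a small affine neighbourhood of $x\in D$, with local parameter $t$.
Let $I$ be the algebra of functions on the scheme of linear isomorphisms from
$\cV$ to $\cV^{(x)}$ over $S_x-x$. A formal horizontal isomorphism gives a
horizontal homomorphism $I\to\CC(\!(t)\!)$. The preimage $I_x$ of $\CC[\![t]\!]$ is a
flat commutative algebra with connection on $S_x$. We have $I_x[t^{-1}]=I$ and
$I_x/tI_x=\CC$. Over $I$, the connections $\cV$ and $\cV^{(x)}$ are isomorphic.
Applying $g$, we see that $g\cV$ and $\cV^{(x)}$ are isomorphic over $gI$, and
that the fibre of $gI_x$ at $x$ is $\one$. Take for $\cR$ the product over
$x\in D$ of the direct images of $I_x\otimes gI_x$.
\end{proof}

\begin{paragr}\label{par:lattices}
This lets us transfer lattices from $\cE_0$ to $\cE$ by Beauville--Laszlo gluing
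\cite{BL}. The symmetric monoidal functor
\[
\QCoh(S)\otimes\cH\to\Mod_{j_*\cO}\times_{\Mod_{j_*\cO\otimes\cR}}\Mod_\cR
\]
is an equivalence. It is fully faithful because tensoring with $\cR$ does not
change $j_*\cO/\cO$. Its right adjoint is conservative: if the fibre product of a
pair $(M_1,M_2)$ vanishes, restriction to $U$ gives $M_1=0$, and the fibre product
is then $M_2$.

Let $F$ be a line bundle on $U$ and let $\cL$ be a vector bundle on $S$ extending
$\cE_0\otimes F$. Gluing $j_*(\cE\otimes F)$ with $\cL\otimes\cR$ gives a dualizable
object $\cE_\cL$ of $\QCoh(S)\otimes\cH$, with a fibre sequence
\begin{equation}\label{eq:lattice}
\cE_\cL\to j_*(\cE\otimes F)\to\bigl(j_*(\cE_0\otimes F)/\cL\bigr)\otimes\one .
\end{equation}
By Serre duality, $\RG(S,\cE_\cL)$ is dualizable in $\cH$. Since $\cR$ is a
$\cD$-module and the isomorphism of Lemma~\ref{lemma:R} is horizontal, the
sequence \eqref{eq:lattice} is functorial for families of operators
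$\lambda\nabla+\omega$ which respect the lattices, where $\lambda$ is a scalar and
$\omega$ is a $1$-form.
\end{paragr}

\begin{prop}\label{prop:finite}
There is a nonempty finite set $B\subset U$ such that the cone $W$ of the
evaluation map $C\to\bigoplus_{x\in B}\cE_x$ is dualizable and satisfies
$\bigwedge^bW=0$ for some $b$.
\end{prop}
\begin{proof}
Choose a function $z$ on $U$ with a pole at every point of $D$ and with simple
zeros. Let $B$ be its set of zeros. We deform $W$ by the Kummer family $z^s$. Let
$T$ be the cone of
\[
\nabla+s\,\frac{dz}z\colon\RG(U,\cE(-B))[s]\to\RG(U,\cE\otimes\Omega^1)[s].
\]
Its fibre at $s=0$ is $W$. For an integer $k\geq0$, multiplication by $z^k$ maps
the fibre at $s=k$ to the fibre at $0$. The cone of this map is an iterated
extension of the cones of multiplication by $1,\dots,k$ on $\cE|_B$. So the fibre
of $T$ at every integer $k\geq0$ is $W$. Let $T'$ be the analogous cone formed on
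$U-B$. The same computation shows that $T\to T'$ becomes invertible over $\CC(s)$.

\emph{A compactification of $T$.} At $x\in D$, decompose the formal completion of
$\cE_0$ by slopes. In slope zero, choose a logarithmic lattice $\cL_0$ whose
residue has no positive integer eigenvalue, and set $\cL_1=\cL_0\,dt/t$. In slope
$\mu>0$, the Levelt--Turrittin decomposition gives a valuation $\nu$ such that
$t\nabla_{\partial_t}$ is the sum of a linear bijection which lowers $\nu$ by
exactly $\mu$ and of an operator which does not lower $\nu$. There we set
$\cL_0=\{\nu\geq0\}$ and $\cL_1=\{\nu\geq-\mu\}\,dt/t$. This defines extensions
$\cL_0$ of $\cE_0(-B)$ and $\cL_1$ of $\cE_0\otimes\Omega^1$ to $S$. On the
quotients by these lattices, $\nabla+s\,dz/z$ is bijective over $\CC(s)$ and for
every integer $s\geq0$. One sees this on graded pieces. In slope zero the operator
is $\operatorname{res}-i+s\operatorname{ord}_x(z)$ with $i\geq1$, and in positive
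slope the term in $s$ does not contribute.

Let $\overline T$ be the cone of
\[
\lambda\nabla+s\,\frac{dz}z\colon
\RG(S,\cE_{\cL_0})\otimes\cO(-1)\to\RG(S,\cE_{\cL_1})\otimes\cO
\]
on the projective line with coordinates $(\lambda:s)$. It is a dualizable object
of $\QCoh(\PP^1)\otimes\cH$. By \eqref{eq:lattice}, its restriction to $\lambda=1$
maps to $T$, and this map is invertible over $\CC(s)$ and at the integers $k\geq0$.
In particular $W$ is dualizable. The fibre of $\overline T$ at $\lambda=0$ is the
cone of multiplication by $dz/z$. This is a finite iterated extension of fibres
$\cE_x$ at the zeros of $dz$ in $U$, and of finite dimensional vector spaces
coming from $D$. It is thus an iterated extension of finitely many copies of
$\one$. So, for large $b$, the fibre of $\bigwedge^b\overline T$ at $\lambda=0$
vanishes. Consequently
\[
Y:=\RG\bigl(\AA^1,\textstyle\bigwedge^b\overline T\bigr)
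\cong\RG\bigl(\PP^1,\bigwedge^b\overline T\bigr)
\]
is a $\CC[s]$-module which is dualizable \emph{as an object of $\cH$}.

\emph{The object $Y^{\otimes N}$ is a torsion module.} Let $N$ be as in
Corollary~\ref{cor:defect}. Let $M$ be the tensor product over $\CC$ of $N$ copies
of the $b$-th tensor power of $T'$ over $\CC[s]$. This is a Mellin transform: up
to a shift, $M$ is the direct image of $\cE^{\boxtimes bN}$ along the map
\[
(U-B)^{bN}\to\Gm^N
\]
which multiplies the values of $z$ in each block of $b$ points. So $M$ is a module
over $\cD(\Gm^N)=\CC[s_1,\dots,s_N]\langle\tau_1^{\pm1},\dots,\tau_N^{\pm1}\rangle$,
where $\tau_i$ shifts $s_i$. By Corollary~\ref{cor:defect} and \ref{par:defect},
the complex $\GH(M\otimes c)$ has defect at most $N-1$ for every $c$. Each of its
cohomology classes therefore has a nonzero annihilator.

Take for $c$ the dual of $Y^{\otimes N}$, and for class the natural map
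$\iota\colon Y^{\otimes N}\to M$. Since $\iota$ commutes with the $s_i$, its
annihilator is a left ideal stable under commutators with the $s_i$. It thus
contains a nonzero element $q(s)\tau^k$, hence a nonzero polynomial in the $s_i$.
On the other hand, $\iota$ becomes split injective over $\CC(s_1,\dots,s_N)$. So
the map from $Y^{\otimes N}$ to its localization at this field is zero. As
$Y^{\otimes N}$ is compact, some nonzero polynomial $q$ acts by zero on it.

Choose integers $k_1,\dots,k_N\geq0$ at which $q$ does not vanish. The fibre of
$Y^{\otimes N}$ at this point is zero, and it equals $(\bigwedge^bW)^{\otimes N}$.
A dualizable object with a vanishing tensor power is zero.
\end{proof}

\begin{cor}\label{cor:frames}
There is a commutative algebra $R$ in $\cH$, having $\one$ as a direct summand,
such that $W\otimes R$ is a finite free $R$-module.
\end{cor}
\begin{proof}
Let $m$ be the largest integer such that $L=\bigwedge^mW\neq0$. Then
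$\bigwedge^2L=0$, because it is a sum of Schur functors of $W$ with more than $m$
rows. So the symmetry of $L\otimes L$ is the identity. Taking a partial trace
gives $\dim L=1$, and evaluation and coevaluation are then mutually inverse. Thus
$L$ is invertible. By \cite[Thm.~3.1]{Iwa}, an object with $\bigwedge^m$ invertible
and $\bigwedge^{m+1}$ zero is the image of the standard representation under a
colimit preserving tensor functor from $\QCoh(B\mathrm{GL}_m)$. Let $R$ be the
image of the regular representation.
\end{proof}

\section{An implicit function theorem}

This section is devoted to the proof of the following statement.

\begin{thm}\label{thm:implicit}
Let $\cV$ be an irreducible connection on a smooth connected affine curve $U$,
with rational exponents and geometric determinant. Let $\Phi_1,\dots,\Phi_m$ be
constructions on $U$. We assume that:
\begin{itemize}
\item[(a)] each $\Phi_i(\cV)$ is geometric;
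\item[(b)] the derivatives $d\Phi_i$ are jointly injective on $\Ext^1(\cV,\cV)$.
\end{itemize}
Then $\cV$ is geometric.
\end{thm}

\begin{rem}
Condition (a) is automatic for constructions with values over the point. For
these, (b) says that every nontrivial first order deformation of $\cV$ leaves one
of the corresponding cohomology jump loci. Local conditions can be imposed in this
way too. For $x\in D$, the fibre at $x$ of the $!$-extension of
$(\cV^{(x)})^\vee\otimes\cV$ is its formal de Rham cohomology, up to a shift. The
derivative of this construction detects every class which is nontrivial on the
formal punctured disc.
\end{rem}

\begin{paragr}\label{par:Z}
Let $r$ be the rank of $\cV$. For a commutative algebra $R'$ in $\cH$, a class in
$\coh^0(C\otimes R')$ is a morphism
\[
\phi\colon\cV\otimes R'\to g\cV\otimes R'.
\]
Its fibres $\phi_x$ are $r\times r$ matrices over $\coh^0(R')$. As $\det\cV$ is
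geometric, $\bigwedge^r\phi$ is an endomorphism of $\det\cV\otimes R'$, that is, an
element of
\[
\coh^0(R')\oplus\bigl(\coh^1_{\mathrm{dR}}(U)\otimes\coh^{-1}(R')\bigr).
\]
Its first component is $\det\phi_x$, which is therefore independent of $x$. Its
second component is nilpotent. By Cramer's rule, $\phi$ is invertible if and only
if $\det\phi_x$ is a unit.

The object $C$ is dualizable by Proposition~\ref{prop:finite}. Hence
\[
Z=\Sym(C^\vee)[(\det\phi_x)^{-1}]
\]
is the universal commutative algebra over which $\cV$ and $g\cV$ are isomorphic.
It is nonzero by Proposition~\ref{prop:group}(c). We think of $\cH$ as the sheaves
on a connected group, and of the image of $\operatorname{Spec}Z$ as the stabilizer
of $\cV$. The next two lemmas express that this stabilizer is open and closed.
\end{paragr}

\begin{lemma}\label{lemma:open}
There is a commutative algebra $E$, in the localizing subcategory generated by
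$Z$, such that $Z\to Z\otimes E$ is invertible.
\end{lemma}
\begin{proof}
Rescaling the universal isomorphism $\phi$ defines a grading of $Z$ by weights.
Let $Z_0$ be the part of weight zero. Put $H=\Ext^1(\cV,\cV)$ and
$A_i=\Ext^*(\Phi_i\cV,\Phi_i\cV)$. By (a) and \eqref{eq:Phi}, the element
$\psi_i=\Phi_i(\phi)$ is a unit of degree zero in $A_i\otimes\coh^*(Z)$. It has
weight $w_i$, the number of occurrences of the variable in $\Phi_i$. Write
$\psi_i=\psi_i^++\psi_i^-$ according to the parity of the degree in $A_i$. The
finitely many coefficients of the $\psi_i^-$ are odd, so they generate a nilpotent
ideal $J\subset\coh^*(Z)$. Thus $\psi_i^+$ is invertible. By (b), there is a
linear map $\rho\colon\bigoplus_iA_i\to H$, zero outside degree $1$, which is a
left inverse of $(d\Phi_i)_i$. The element
\[
\eta=\rho\bigl(((\psi_i^+)^{-1}\psi_i^-)_i\bigr)\in H\otimes\coh^{-1}(Z_0)
\]
defines a morphism from the exterior algebra $\Lambda=\Sym(H^\vee[1])$ to $Z_0$.
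We set $E=Z_0\otimes_\Lambda\CC$. It is a colimit of shifts of $Z_0$, and $Z_0$ is
a direct summand of $Z$.

Composition with $\phi$ identifies $C\otimes Z$ with $(\CC\oplus H[-1])\otimes Z$.
Hence $Z\otimes Z\cong Z[a^{\pm1}]\otimes\Lambda$, and the two universal
isomorphisms are related by $\phi_2=\phi_1\circ a(1+\kappa)$, where $\kappa$ is the
tautological element of $H\otimes\Lambda$. Taking weight zero in the second factor
gives $Z\otimes Z_0\cong Z\otimes\Lambda$. By multilinearity,
\[
\Phi_i(\phi_2)=\Phi_i(\phi_1)\,a^{w_i}\bigl(1+d\Phi_i(\kappa)+\cdots\bigr),
\]
where the dots stand for terms of degree at least $2$ in $\kappa$. Modulo $J$, we
thus have $1\otimes\eta=\kappa+\cdots$. So the map
$Z\otimes\Lambda\to Z\otimes Z_0$ defined by $1\otimes\eta$ induces a map of finite
free $\coh^*(Z)$-modules which is invertible modulo the nilpotent ideal $J$. It is
therefore invertible, and
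$Z\otimes E=(Z\otimes Z_0)\otimes_\Lambda\CC\cong Z$.
\end{proof}

\begin{paragr}\label{par:fields}
We will use the following fact \cite{Nee}. For an ideal $I$ in a noetherian ring
$P$, the complexes with $I$-power torsion cohomology form the localizing
subcategory generated by the residue fields of the primes containing $I$. In
particular, if $R'$ is a nonzero $P$-algebra in $\cH$, then $R'\otimes_PK\neq0$
for some residue field $K$ of $P$. All tensor products are derived.
\end{paragr}

\begin{lemma}\label{lemma:closed}
Let $K$ be a field containing $\CC$, let $R'$ be a nonzero commutative $K$-algebra
in $\cH$, and let $\phi\colon\cV\otimes R'\to g\cV\otimes R'$ be a morphism. If
some fibre $\phi_x$ is a nonzero matrix with entries in $K$, then $\phi$ is
invertible.
\end{lemma}
\begin{proof}
Suppose not. Then $\det\phi_x=0$, so all fibres of $\phi$ have determinant zero.
Choose $\underline x=(x_1,\dots,x_N)$ in the open set $U_N$ of
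Proposition~\ref{prop:nodelta}, with $x_i\neq x$. The entries of the matrices
$\phi_{x_i}$ make $R'$ an algebra over a polynomial ring over $K$. By
\ref{par:fields}, after changing $K$ and $R'$, we may assume that these entries
lie in $K$. Choose nonzero vectors $v_i\in\cV_{x_i}\otimes K$ killed by
$\phi_{x_i}$.

Let $\cV_i\subset\cV_K(*x_i)$ be the preimage of $\delta_{x_i}\otimes Kv_i$ under
the projection to $\cV_K(*x_i)/\cV_K$. Apply to $\phi$ the natural fibre sequence
$M\to M(*x_i)\to\delta_{x_i}\otimes M_{x_i}$. As $\phi_{x_i}(v_i)=0$, we obtain a
morphism $\cV_i\otimes_KR'\to g\cV\otimes R'$ which agrees with $\phi$ away from
$x_i$. The exterior product of these morphisms gives a map of
$\cD(U^N)\otimes K$-modules
\[
\cV_1\boxtimes_K\dots\boxtimes_K\cV_N\to
\coh^0\GH\bigl((g\cV)^{\boxtimes N}\otimes R'\bigr).
\]
Evaluation at $(x,\dots,x)$ shows that it is nonzero on the submodule
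$\cV_K^{\boxtimes N}$. This submodule is simple. It is also essential, since the
source is torsion free and generically equal to it. So the map is injective. But
its source has $\delta_{\underline x}\otimes K$ as a quotient, which contradicts
Proposition~\ref{prop:nodelta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:implicit}]
Let $E$ be as in Lemma~\ref{lemma:open} and let $F$ be the fibre of $\one\to E$.
Then $F\otimes Z=0$. Let $R$ be as in Corollary~\ref{cor:frames}. We have a fibre
sequence
\[
C\otimes R\to\bigoplus_{x\in B}\operatorname{End}(\cV_x)\otimes R
\xrightarrow{\ \alpha\ }W\otimes R ,
\]
in which $\alpha$ is a map of finite free modules. The entries of $\alpha$ define
a morphism from a polynomial ring $P$ to $R$. Let $I\subset P$ be the ideal of
minors whose size is the rank of the source of $\alpha$.

Over $Z\otimes R$, the fibres of the universal isomorphism form a vector killed by
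$\alpha$, whose coordinates generate the unit ideal. So $I$ maps to zero in
$\coh^0(Z\otimes R)$. Hence $Z\otimes R$ is an $I$-power torsion module, and so is
$E\otimes R$.

Let $K$ be the residue field of a prime containing $I$, and put
$R'=R\otimes_PK$. The matrix $\alpha$ kills a nonzero vector with entries in $K$.
This vector lifts to a class $\phi\in\coh^0(C\otimes R')$. By
Lemma~\ref{lemma:closed}, either $R'=0$ or $\phi$ makes $R'$ a $Z$-algebra. In both
cases $F\otimes R'=0$. By \ref{par:fields}, the local cohomology of $F\otimes R$
along $I$ vanishes. So there is no nonzero $P$-linear map from an $I$-power
torsion module to a shift of $F\otimes R$.

The boundary map $E\to F[1]$ thus vanishes after tensoring with $R$. Since $\one$
is a direct summand of $R$, it vanishes. Hence $\one\cong E\oplus F$. We have
$\GH(\one)=\CC$, and $E\neq0$ because $Z\neq0$. Therefore $\one\cong E$ lies in the
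localizing subcategory generated by $Z$.

It follows that $g\cV$ lies in the localizing subcategory generated by
$g\cV\otimes Z\cong\cV\otimes Z$. Applying $\GH$, we find that $\pi\cV$ lies in the
localizing subcategory generated by $\cV$. Its cohomology modules are thus unions
of iterated extensions of $\cV$. Moreover $\pi\cV\neq0$, since its fibres are those
of $\cV$ by Lemma~\ref{lemma:pi}. So $\cV$ is a subquotient of a cohomology module
of the geometric object $\pi\cV$, and Lemma~\ref{lemma:simple} concludes.
\end{proof}

\section{Extraction of roots}

We first record two standard facts, which provide the hypotheses of
Theorem~\ref{thm:implicit}.

\begin{lemma}\label{lemma:exponents}
A geometric connection on a curve has rational exponents.
\end{lemma}
\begin{proof}
After a ramified covering and a twist by some $e^p$, it suffices to see that the
moderate nearby cycles of a geometric holonomic module have quasi-unipotent
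monodromy. Nearby cycles are exact and commute with proper direct images. By
resolution of singularities, we are reduced to the nearby cycles of a meromorphic
connection $e^h$ along a monomial $x^a$, in local coordinates where $h$ is either
regular or a unit times $x^{-b}$ with $b_1>0$. The first case is classical. In the
second, put $u_k=x^{k+sa}e^h$ for a multi-index $k$. If $b_i>0$, applying
$x_1\partial_1$ to $u_{k+b}$ shows that $u_k\in\cD[s]\,x_iu_k$. If $b_i=0$, applying
the regular vector field $\partial_i-(\partial_ih/\partial_1h)\partial_1$ to
$x_iu_k$ shows that $(k_i+1+a_is)u_k\in\cD[s]\,x_iu_k$. So the Bernstein
polynomials have rational roots.
\end{proof}

\begin{lemma}\label{lemma:rankone}
Let $\cL$ be a connection of rank one on a curve $U$. If $\cL^{\otimes m}$ is
geometric for some $m\geq1$, so is $\cL$.
\end{lemma}
\begin{proof}
After shrinking $U$, we have $\cL=(\cO,d+\omega)$. The form $\omega$ is the pullback
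of an invariant form $\omega_J$ on a generalized Jacobian $J$
\cite[Ch.~V]{Ser59}. For large $k$ the sum map $U^k\to J$ is dominant. Its
composite with multiplication by $m$ pulls $(\cO,d+\omega_J)$ back to
$(\cL^{\otimes m})^{\boxtimes k}$. So $(\cO,d+\omega_J)$ is geometric, and so is
$\cL$.
\end{proof}

\begin{thm}\label{thm:roots}
Let $\cV$ be a connection on a smooth complex variety $X$. If $\cV^{\otimes m}$ is
geometric for some $m\geq1$, then $\cV$ is geometric.
\end{thm}
\begin{proof}
The hypothesis passes to subquotients, so we assume that $X$ is connected and
$\cV$ is irreducible. We argue by induction on $\dim X$.

Let $X$ be a curve, which we may take affine. By Lemma~\ref{lemma:exponents},
$\cV^{\otimes m}$ has rational exponents, hence so has $\cV$. By
Lemma~\ref{lemma:rankone}, $\det\cV$ is geometric. The derivative of
$\Phi(M)=M^{\otimes m}$ is induced by the natural map
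$\operatorname{End}(\cV)\to\operatorname{End}(\cV^{\otimes m})$. This map is split
injective, because it comes from an injection of representations of
$\mathrm{GL}_r$. So Theorem~\ref{thm:implicit} applies.

Let $\dim X\geq2$. It suffices to find a nonzero geometric quotient of the
pullback of $\cV$ to a variety \'etale over $X$. Indeed, by adjunction and
irreducibility, $\cV$ then embeds generically in the direct image of that
quotient. So we may assume that there is a smooth morphism $p\colon X\to T$ with a
section $\sigma$, whose geometric fibres are connected curves. By induction,
$\sigma^!\cV$ is geometric.

All our data are defined over a countable algebraically closed field $k$. Let
$t\in T(\CC)$ be generic over $k$. By the case of curves, $\cV|_{X_t}$ is geometric.
By the proof of Lemma~\ref{lemma:simple}, it has a nonzero map to a cohomology
module of some $f_*e^h$. There is a field isomorphism
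$\CC\cong\overline{\CC(T)}$ which identifies $(X_t,\cV|_{X_t})$ with the geometric
generic fibre. We transport $f$, $h$ and this map by it, and spread them out.
After an \'etale base change on $T$, we get a geometric connection $\cW$ on a dense
open subset of $X$ and a nonzero $\CC(X)$-linear map $\cV\to\cW$ which is
horizontal along the fibres of $p$.

Such maps form a finite dimensional $\CC(T)$-vector space with an integrable
connection. After shrinking $T$, it defines a connection $\cA$ on $T$, and the
evaluation map $\cV\otimes p^!\cA\to\cW$ is horizontal. Replace $\cW$ by the image
of this map. Being generically a quotient of a connection on $X$, it extends to a
connection on $X$, which is still geometric. The map
$p^!\cA\to\cV^\vee\otimes\cW$ is injective, since horizontal sections which are
independent over the constants are independent over $\CC(X)$. Hence
$\cA\subset\sigma^!\cV^\vee\otimes\sigma^!\cW$ is geometric. The image of the
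nonzero map $\cV\to\cW\otimes p^!\cA^\vee$ is the required quotient.
\end{proof}

A principal bundle with an integrable connection is called geometric if the
connections attached to all representations of its structure group are geometric.

\begin{cor}\label{cor:isogeny}
Let $G'\to G$ be a homomorphism of linear algebraic groups with finite kernel. A
$G'$-bundle with an integrable connection is geometric if and only if the induced
$G$-bundle is geometric.
\end{cor}
\begin{proof}
One implication is clear. For the other, we may replace $G'$ by the differential
Galois group. After a finite \'etale cover, it is connected, so the kernel is
central, say of order $m$. If $V$ is an irreducible representation of $G'$, the
kernel acts trivially on $V^{\otimes m}$. So $V^{\otimes m}$ is a subquotient of a
representation of $G$, and Theorem~\ref{thm:roots} applies.
\end{proof}

\begin{paragr}
A lift through an isogeny always exists \'etale locally, where the connection is
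given by a $1$-form with values in the common Lie algebra. For instance, every
orthogonal geometric connection has, \'etale locally, a geometric spinor
connection.

Fix a small ball in a smooth connected variety $X$. A meromorphic function on it
is \emph{holonomic} if its derivatives span a finite dimensional vector space over
$\CC(X)$. It is an \emph{exponential period function} if the connection so
defined on a dense open subset of $X$ is geometric.
\end{paragr}

\begin{cor}\label{cor:functions}
A holonomic function which is algebraic over the field generated by the
exponential period functions is an exponential period function.
\end{cor}
\begin{proof}
Let $u$ be the function and $\cV$ its connection. Then $u$ is algebraic over the
Picard--Vessiot field of some geometric connection $\cW$. Let $G$ be the Galois
group of $\cV\oplus\cW$, and let $H$ be the kernel of its action on $\cW$. The
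identity component $H^\circ$ fixes $u$. It is normal in $G$, so it fixes all
conjugates of $u$. Thus $\cV$ comes from a representation of $G/H^\circ$, and we
apply Corollary~\ref{cor:isogeny} to $G/H^\circ\to G/H$.
\end{proof}

\begin{cor}\label{cor:convolution}
Let $M$ be a simple holonomic module on $\AA^n$. If the direct image of
$M^{\boxtimes m}$ by the sum map is geometric for some $m\geq1$, then $M$ is
geometric.
\end{cor}
\begin{proof}
The Fourier transform preserves geometric objects, and exchanges convolution with
tensor product up to a shift. So $\widehat M^{\otimes m}$ is geometric. The simple
module $\widehat M$ is the minimal extension of a connection $\cV$ on a smooth
locally closed subvariety. Pulling back to this subvariety shows that
$\cV^{\otimes m}$ is geometric. Hence so are $\cV$, $\widehat M$ and $M$.
\end{proof}

\begin{rem}\label{rem:surfaces}
Theorem~\ref{thm:roots} holds in every dimension because its hypothesis survives
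restriction to curves. Rigidity does not. The inequality $en<n^2(\gamma-1)$ behind
Proposition~\ref{prop:nodelta} is also special to curves. On a surface, a twist by
two connections of rank $n$ pulled back from curves has cohomology of dimension
quadratic in $n$, like the number of its parameters. We do not know how to bound
the defect in that case.
\end{rem}

\begin{thebibliography}{Katz96}
\bibitem[Aoki]{Aoki} K. Aoki, \emph{Berkovich $2$-motives and normed ring stacks},
arXiv:2603.01877.
\bibitem[Ari]{Ari} D. Arinkin, \emph{Rigid irregular connections on $\PP^1$},
Compos. Math. \textbf{146} (2010).
\bibitem[Ay]{Ay} J. Ayoub, \emph{L'alg\`ebre de Hopf et les groupes de Galois
motiviques d'un corps de caract\'eristique nulle, I}, J. Reine Angew. Math.
\textbf{693} (2014).
\bibitem[BL]{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente},
C. R. Acad. Sci. Paris \textbf{320} (1995).
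\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Opers}, arXiv:math/0501398.
\bibitem[BW]{BW} N. Budur and B. Wang, \emph{Absolute sets and the decomposition
theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).
\bibitem[Cis]{Cis} D.-C. Cisinski, \emph{Completion of motivic sheaves},
preprint, 2025.
\bibitem[Del]{Del} P. Deligne, \emph{\'Equations diff\'erentielles \`a points
singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[F{\ae}]{Fae} J. F{\ae}rgeman, \emph{Motivic realization of rigid $G$-local
systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.
\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen, \emph{On the geometric
Langlands conjecture}, J. Amer. Math. Soc. \textbf{15} (2002).
\bibitem[FJ]{FJ} J. Fres\'an and P. Jossen, \emph{Exponential motives}, book
manuscript.
\bibitem[GLC]{GLC} D. Gaitsgory and S. Raskin, with D. Arinkin, D. Beraldo,
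J. Campbell, L. Chen, J. F{\ae}rgeman, K. Lin and N. Rozenblyum, \emph{Proof of the
geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051,
2409.08670, 2409.09856.
\bibitem[GR]{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic
geometry, Vol.~II}, Math. Surveys Monogr. 221, Amer. Math. Soc., 2017.
\bibitem[Iwa]{Iwa} I. Iwanari, \emph{Tannaka duality and stable
infinity-categories}, J. Topol. \textbf{11} (2018).
\bibitem[Katz87]{Katz87} N. Katz, \emph{On the calculation of some differential
Galois groups}, Invent. Math. \textbf{87} (1987).
\bibitem[Katz96]{Katz96} N. Katz, \emph{Rigid local systems}, Ann. of Math. Stud.
139, Princeton Univ. Press, 1996.
\bibitem[Kim]{Kim} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some
sense}, Math. Ann. \textbf{331} (2005).
\bibitem[Kon]{Kon} M. Kontsevich, \emph{Holonomic $\cD$-modules and positive
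characteristic}, Jpn. J. Math. \textbf{4} (2009).
\bibitem[Lam]{Lam} Y. H. J. Lam, \emph{Invariant subvarieties, reflection groups,
and non-abelian Hodge theory}, arXiv:2612.23333.
\bibitem[Lur]{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem[Moc]{Moc} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor
$\cD$-modules}, Ast\'erisque \textbf{340} (2011).
\bibitem[Nee]{Nee} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology
\textbf{31} (1992).
\bibitem[Pat16]{Pat2} S. Patrikis, \emph{Generalized Kuga--Satake theory and rigid
local systems, II: rigid Hecke eigensheaves}, Algebra Number Theory \textbf{10}
(2016).
\bibitem[Pat19]{Pat} S. Patrikis, \emph{Variations on a theorem of Tate}, Mem.
Amer. Math. Soc. \textbf{258} (2019).
\bibitem[Ras]{Ras} S. Raskin, \emph{A generalization of the $b$-function lemma},
Compos. Math. \textbf{157} (2021).
\bibitem[Ser59]{Ser59} J.-P. Serre, \emph{Groupes alg\'ebriques et corps de
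classes}, Hermann, 1959.
\bibitem[Ser94]{Ser94} J.-P. Serre, \emph{Propri\'et\'es conjecturales des groupes
de Galois motiviques et des repr\'esentations $\ell$-adiques}, Motives, Proc.
Sympos. Pure Math. 55, Part 1, Amer. Math. Soc., 1994.
\bibitem[Sim]{Sim} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math.
IH\'ES \textbf{75} (1992).
\bibitem[Skl]{Skl} E. Sklyanin, \emph{Separation of variables: new trends}, Progr.
Theoret. Phys. Suppl. \textbf{118} (1995).
\end{thebibliography}
\end{document}
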